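\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{Linear Boltzmann equation and quantum diffusion\\ for a polaron at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\rd}{{\rm d}}
\newcommand{\e}{\varepsilon}
\newcommand{\bR}{{\bf R}}
\newcommand{\bH}{{\bf H}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cV}{{\cal V}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cR}{{\cal R}}
\newcommand{\wh}{\widehat}
\newcommand{\bx}{\bar x}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\renewcommand{\Re}{{\rm Re}\,}
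\renewcommand{\Im}{{\rm Im}\,}

\begin{document}
\maketitle

\begin{abstract}
We study an electron coupled to optical phonons in $d\ge3$ dimensions. The coupling is fixed and may be arbitrarily strong. The small parameter is the density $\e$ of thermal phonons. For initial states of low energy we prove that the dressed electron obeys a linear Boltzmann equation. Its dispersion relation is the exact polaron energy, and its collision kernel is the exact polaron--phonon scattering rate. The approximation holds up to times $\e^{-1-\kappa}$, beyond the kinetic scale, where the position distribution solves a heat equation.
\end{abstract}

\tableofcontents

\section{Introduction}

An electron in a polar crystal carries a cloud of virtual phonons. The dressed particle is called the polaron. A slow polaron moves freely at zero temperature, and it is deflected by real phonons when the crystal is warm.

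Erd\H os \cite{E} derived a linear Boltzmann equation for an electron in a thermal phonon field by sending the coupling constant to zero. In that limit the cloud disappears and the collision kernel is given by the golden rule. In many materials, however, the coupling is not small. The transport theory used for them \cite{S,K,LK} takes the density of thermal phonons as its small parameter and postulates a Boltzmann equation for the polaron itself.

In this paper we derive such an equation from the Schr\"odinger dynamics at every coupling strength, and we follow the motion into the diffusive regime. Let $\e=(e^\beta-1)^{-1}$ be the occupation number of a phonon mode at inverse temperature $\beta$. The macroscopic position and time are $X=\e x$ and $T=\e t$. The limiting equation is
\begin{equation}\label{boltz}
\partial_TF_T+\nabla E(P)\cdot\nabla_XF_T=\cQ F_T,\qquad
(\cQ F)(P)=\int\sigma(P',P)\big[F(P')-F(P)\big]\rd P' .
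\end{equation}
Both $E$ and $\sigma$ are determined by the interacting Hamiltonian at zero temperature.

\subsection{Definitions}

The Fourier transform is unitary, scalar products are linear in the second argument, and $\la x\ra=(1+x^2)^{1/2}$. Let $\cF$ be the bosonic Fock space over $L^2(\bR^d)$, with vacuum $\Omega$, number operator $N$ and momentum $P_f$. Annihilation operators are written $a_y$ in position space and $a_k$ in momentum space. For a form factor $v$ we put $v_x(y)=v(y-x)$ and $\phi(v_x)=a(v_x)+a^*(v_x)$.

We set the electron mass and the phonon frequency equal to one. On $\cH=L^2(\bR^d)\otimes\cF$ the Hamiltonian is
$$
H=\tfrac12p^2+N+\phi(v_x),\qquad p=-i\nabla_x .
$$
On states $e^{i(P-P_f)\cdot x}\psi$ of total momentum $P$ it acts as
$$
H(P)=\tfrac12(P-P_f)^2+N+\phi(v).
$$
The polaron energy is $E(P)=\inf{\rm spec}\,H(P)$, and $E_0=E(0)$.

We describe the thermal field directly in infinite volume, in the Araki--Woods representation \cite{AW}. The physical annihilation operator is $\sqrt{1+\e}\,a_y+\sqrt\e\,b_y^*$, where $b$ acts on a second copy $\cF_b$ of the Fock space. The dynamics on $\cH\otimes\cF_b$ is generated by
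\begin{equation}\label{bH}
\bH=\tfrac12p^2+N-N_b+\sqrt{1+\e}\,\phi(v_x)+\sqrt\e\,\big(b(v_x)+b^*(v_x)\big).
\end{equation}
By Nelson's commutator theorem, $\bH$ is essentially self-adjoint on the domain of $p^2+N+N_b$. The vector $\Omega\otimes\Omega$ represents thermal equilibrium of the free phonons. Creation of a $b$-quantum means that a thermal phonon has been absorbed.

\subsection{Assumptions}\label{sec:ass}

We assume that $d\ge3$ and that $v\in C_c^\infty(\bR^d)$ is real, radial and not identically zero. {\it There is no condition on the size of $v$.} Note that $\wh v$ is entire, so it is nonzero almost everywhere.

We use the following known facts \cite{F,GL,M}. The essential spectrum of $H(P)$ lies in $[E_0+1,\infty)$. The number $E_0$ is a simple eigenvalue of $H(0)$. Finally, $E(P)>E_0$ for $P\ne0$, and $\liminf_{|P|\to\infty}E(P)>E_0$.

By analytic perturbation theory there is an $r_1>0$ such that, for $|P|\le2r_1$, the energy $E(P)$ is a simple isolated eigenvalue with an analytic normalized eigenvector $\psi_P$. The function $E$ is radial and its first nonconstant Taylor term is positive. After decreasing $r_1$, its first two radial derivatives are positive on $(0,2r_1]$, and $\la\psi_{P'},\psi_P\ra\neq0$ on this ball.

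We fix $E_1\in(E_0,E_0+1)$ so close to $E_0$ that the only spectrum of the operators $H(P)$ in a neighborhood of $(-\infty,E_1]$ consists of the eigenvalues $E(P)$ with $|P|<r_1$. The states of $H$ with energy below $E_1$ are then exactly the wave packets
$$
\cP f=(2\pi)^{-d/2}\int\wh f(P)\,e^{i(P-P_f)\cdot x}\psi_P\,\rd P,\qquad {\rm supp}\,\wh f\subset\{E(P)\le E_1\}.
$$
We study the evolution $\Psi_t=e^{-it\bH}(\cP f\otimes\Omega)$ with $\|f\|=1$.

\subsection{Main Theorem}

Write $E=E(P)$, $E'=E(P')$ and $k'=P-k-P'$. The scattering amplitude and the collision kernel are
\begin{align}
\tau(P',P,k)&=-\wh v(k)\wh v(k')\Big\la\psi_{P'},\Big[\frac1{H(P-k)-E-1-i0}+\frac1{H(P-k')-E+1}\Big]\psi_P\Big\ra,\label{tau}\\
\sigma(P',P)&=2\pi\,\delta(E'-E)\int|\tau(P',P,k)|^2\rd k .\label{sigma}
\end{align}
By rotation invariance, the density of $\sigma$ on an energy shell depends only on the angle between $P$ and $P'$. We define
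$$
\nu(P)=\int\sigma(P',P)\rd P',\quad
\nu_1(P)=\int\sigma(P',P)\Big(1-\frac{P\cdot P'}{P^2}\Big)\rd P',\quad
D(P)=\frac{|\nabla E(P)|^2}{d\,\nu_1(P)} .
$$
The electron carries only part of the polaron momentum. For a function $g$ of the electron momentum we therefore put $\tilde g(P)=\la\psi_P,g(P-P_f)\psi_P\ra$.

\begin{theorem}\label{thm}
There are a number $\kappa>0$, depending only on $d$, and a locally finite set $\cE\subset(E_0,E_1)$ with the following properties.

(i) On every shell $E(P)=E\in(E_0,E_1)\setminus\cE$, the kernel (\ref{sigma}) is well defined and has a smooth, strictly positive density.

(ii) Let $\wh f$ be smooth, with compact support in $\{P:E(P)\in(E_0,E_1)\setminus\cE\}$. Let $F_T$ solve (\ref{boltz}) with $F_0=\delta(X)|\wh f(P)|^2$, and let $g$ be a constant plus a Schwartz function. Then for small $\e$, all $0\le T\le\e^{-\kappa}$ and all $|\xi|\le\e^{-\kappa}$,
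\begin{equation}\label{main}
\Big|\big\la\Psi_{T/\e},e^{i\e\xi\cdot x}g(p)\Psi_{T/\e}\big\ra-\int e^{i\xi\cdot X}\tilde g(P)F_T(\rd X\rd P)\Big|\le C\e^\kappa .
\end{equation}

(iii) For every initial state $\cP f$ of energy below $E_1$, the left side of (\ref{main}) tends to zero uniformly in the same range of $T$ and $\xi$. If $T=T_\e\to\infty$ and $T_\e\le\e^{-\kappa}$, then for every $\xi\in\bR^d$
\begin{equation}\label{heat}
\lim_{\e\to0}\big\la\Psi_{T/\e},e^{i\e\xi\cdot x/\sqrt T}\Psi_{T/\e}\big\ra=\int|\wh f(P)|^2e^{-D(P)|\xi|^2}\rd P .
\end{equation}
\end{theorem}

In microscopic units, the diffusion constant at momentum $P$ is thus asymptotically $e^\beta D(P)$. Macroscopic initial profiles are obtained by taking mixtures of translates of $f$.

\medskip
{\it Remark 1.} Earlier derivations for an electron in a phonon field need a small coupling constant. This is the case for the kinetic limit in \cite{E}. It is also the case in \cite{DF,DK}, where diffusion is proved for all times for a heavy lattice particle with an internal degree of freedom. To our knowledge, Theorem \ref{thm} is the first derivation of a kinetic equation for a particle whose dressing by the field is not perturbative.

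\medskip
{\it Remark 2.} For static random potentials, the Boltzmann equation was derived at weak coupling in \cite{Sp,EY} and at low density in \cite{EE}. Times beyond the kinetic scale were first reached in \cite{ESY}; see also \cite{H}. The form of (\ref{heat}) is modeled on \cite{ESY}. In all these models the particle propagates freely between collisions and the scatterers have no dynamics.

\medskip
{\it Remark 3.} At zero temperature, the spectral and scattering theory below the two-phonon threshold was developed in \cite{AMZ} for small coupling and in \cite{MR,DM} for arbitrary coupling. We need smoothness of the scattering states in all parameters, and we prove it separately. The pull-through formula \cite{F} and the identification map for distant bosons \cite{DG} are standard tools that we borrow from this field.

\medskip
{\it Remark 4.} We do not treat the singular Fr\"ohlich form factor, initial energies above $E_1$, or energies that approach $E_0$ as $\e\to0$. Nor do we prove diffusion for all times at a fixed temperature. The exponent $\kappa$ is small and we have not computed it.

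\medskip
{\it Convention.} A constant $C$ in an exponent depends only on $d$. Other constants may depend on $v$, $f$ and $g$, but never on $\e$.

\section{Structure of the proof}

We cannot expand in $v$, so we expand around the interacting Hamiltonian $H$. A collision creates a $b$-quantum and leaves a real phonon behind. These two particles do not move, and they record where the collision took place. We define an effective dynamics for the polaron and its records, and then show that it solves the true equation up to a small error.

\subsection{Scattering of one phonon}

On the $n$-phonon sector let $Y=(1+y_1^2+\dots+y_n^2)^{1/2}$. A vector $F\in\cF$ is called {\it localized} if all the norms $\|F\|_m=\|(1+P_f^2)(Y+N)^mF\|$ are finite.

\begin{proposition}\label{prop:scat}
There is a locally finite set $\cE\subset(E_0,E_1)$ such that the following holds when $E=E(P)$ ranges over a compact subset of $(E_0,E_1)\setminus\cE$. Let $\theta$ be a smooth function, equal to one near $0$ and supported close to $0$. Put $K=P-k$ and $\tau_\theta=\theta(E'-E)\tau$.

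The amplitude (\ref{tau}) extends to a smooth function, and there is a smooth family $\ell(P,k)$ of localized vectors, such that
\begin{equation}\label{eig}
(H(K)-E-1)\ell+\wh v(k)\psi_P=\int\tau_\theta\Big[a^*_{K-P'}+\frac{\wh v(K-P')}{E'-E-i0}\Big]\psi_{P'}\,\rd P' .
\end{equation}
Both $\tau$ and $\ell$ decay rapidly in $k$, together with all derivatives. The outgoing wave
\begin{equation}\label{chi}
\chi(P,k)=\ell(P,k)-\int\frac{\tau_\theta}{E'-E-i0}\,a^*_{K-P'}\psi_{P'}\,\rd P'
\end{equation}
does not depend on $\theta$, and
\begin{equation}\label{opt}
\wh v(k)\,\Im\la\psi_P,\chi\ra=-\pi\int\delta(E'-E)|\tau|^2\rd P' .
\end{equation}
Finally, $\tau(P',P,\cdot)$ does not vanish identically when $E'=E$.
\end{proposition}

This is proved in Section \ref{sec:scat}. It contains part (i) of the Theorem. We define
\begin{equation}\label{Sigma}
\Phi_P=\int\wh v(k)\chi(P,k)\rd k+\tfrac12\phi(v)\psi_P,\qquad
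\Sigma(P)=\la\psi_P,\Phi_P\ra,
\end{equation}
and $q_P=-(H(P)-E)^{-1}(\Phi_P-\Sigma(P)\psi_P)$, where the inverse is taken on the complement of $\psi_P$. The vectors $\Phi_P$ and $q_P$ are localized and smooth in $P$. Indeed, when the momentum $K-P'$ of the created phonon is fixed, the $k$-integral in (\ref{Sigma}) becomes an integral over $P'$, and this removes the singularity in (\ref{chi}). The self-energy $\Sigma$ is radial, and $\Im\Sigma=-\nu/2$ by (\ref{opt}).

\subsection{The effective dynamics}

From now on $f$ is as in part (ii) of the Theorem. We put
$$
\La=\e^{-\kappa},\qquad\eta=\e/\La,\qquad n_*=\lceil\La^2\rceil .
$$
Three more parameters $S\ll\Theta\ll L$ are fixed powers of $\La$. They are chosen in this order in Section \ref{sec:err}, and $\kappa$ is chosen last. In particular, any factor $(\La S\Theta L)^C$ that occurs may be assumed to be at most $\e^{-1/10}$.

A function of momentum variables, with scalar or localized values, is called {\it $B$-tame} if its Schwartz seminorms of total order $m$ are at most $C_mB^{C(m+1)}$. The order counts derivatives, powers of the momenta, and the index of the norm $\|\cdot\|_m$.

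Choose $\delta_1>0$ so that the closed $3\delta_1$-neighborhood of the energies in ${\rm supp}\,\wh f$ lies in $(E_0,E_1)\setminus\cE$. We take $\theta(s)=\theta_0(n_*s/\delta_1)$, with $\theta_0$ supported in $[-1,1]$. Then $n_*+1$ collisions change the energy by at most $2\delta_1$. Let $\zeta(P)$ be a radial cutoff, equal to one on the $2\delta_1$-neighborhood and supported in the $3\delta_1$-neighborhood. We multiply $\tau$, $\ell$, $q$, $\Sigma$ and the kernel of $\cP$ by $\zeta(P)$, without changing the notation. Then $\tau_\theta$ and $\ell$ are $\La$-tame, because by (\ref{chi}) a change of $\theta$ changes $\ell$ by a nonsingular integral.

The effective Hilbert space is
$$
\cH_{\rm eff}=L^2(\bR^d)\otimes\cF_c\otimes\cF_b .
$$
The first factor describes the polaron, with position $\bx$ and momentum $P$. The Fock space $\cF_c$, with operators $c_y$, holds the real phonons that have been left behind. The collision vertex is
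$$
(\wh{\cV u})(P')=\int\tau_\theta(P',P,k)\,c^*_{P-k-P'}\,b_k^*\,\wh u(P)\,\rd P\rd k .
$$
In position space, $\cV$ has a $\La$-tame kernel in the differences of the four positions involved.

Let $\Pi$ be the projection onto the configurations in which no ball of radius $2L$ contains three $c$-phonons. It commutes with $\bx$, $P$ and $b$. We also write $u^-={\bf1}(N_c<n_*)u$.

It is convenient to switch the initial state on smoothly. Take $\gamma\in C_c^\infty(0,1)$ such that $\wh\gamma(z)=\int e^{isz}\gamma(s)\rd s$ has no zeros on $[E_0,E_1]$, and put $f'=\wh\gamma(E(P))^{-1}f$. The effective dynamics is
\begin{equation}\label{eff}
i\partial_tu=\big(E(P)+\e\Sigma(P)\big)u+\sqrt\e\,\Pi\cV u^-+i\gamma(t)f',\qquad u(0)=0 .
\end{equation}
Here $f'$ carries no phonons. The solution satisfies $u=\Pi u$ and $N_c=N_b\le n_*$, and its momenta lie in the region where $\zeta=1$.

\subsection{Statement of the Main Lemma}

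To return to the physical space we dress the polaron and add the $c$-phonons to the field. Let $\vartheta$ be smooth, with $0\le\vartheta\le1$, equal to one for $|y|\le1$ and zero for $|y|\ge2$. Let $\Gamma_x$ act on $\cH$ as multiplication by $\prod_j\vartheta((y_j-x)/L)$. Define $\cI:\cH\otimes\cF_c\otimes\cF_b\to\cH\otimes\cF_b$ by
$$
\cI\big(\Phi\otimes c^*(f_1)\cdots c^*(f_n)\Omega\big)=a^*(f_1)\cdots a^*(f_n)\,\Gamma_x\Phi ,
$$
with the identity acting on $\cF_b$.

\begin{lemma}[Main Lemma]\label{lem:main}
For $1\le t\le\La/\e$ we have $\|\Psi_t-\cI\cP u(t)\|\le C\La^{-1}$.
\end{lemma}

The difficulty is that the residual of the approximation has size $\e$. Over a time $\La/\e$ this is just too large. It comes from two thermal phonons arriving together and from recollisions, and these processes take place at energies where we have no scattering theory for $H$. Lemma \ref{lem:avg} controls them by an average over the energy. This needs no spectral information on $H$.

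\section{Scattering at zero temperature}\label{sec:scat}

In this section we prove Proposition \ref{prop:scat}.

\subsection{Weighted estimates}

Let $\cF_\delta$ be the space with norm $\|e^{\delta Y}F\|$. On the $n$-phonon sector, $P_f=-i\sum_j\nabla_j$. The first derivative of $Y$ along $\sum_j\nabla_j$ is at most $\sqrt n$, and the second is $O(n)$. Creating a phonon in ${\rm supp}\,v$ changes $Y$ by a bounded amount. Moreover $N$ and $(K-P_f)^2$ are bounded relative to $H(K)$, uniformly in $K$. Consequently
$$
e^{\pm\delta Y}H(K)e^{\mp\delta Y}-H(\Re K)
$$
is an $O(\delta)$ perturbation relative to $H(\Re K)$, for $|\Im K|\le\delta$.

We fix a small $\delta>0$. Then $\psi_P$ is analytic with values in $\cF_\delta$. Every resolvent or reduced resolvent below whose argument stays away from the spectrum is uniformly bounded and analytic on $\cF_{\pm\delta}$.

Similarly, the commutator of $H(K)$ with $(Y+N)^m$ is a relatively bounded operator times $(Y+N)^{m-1}$. By induction, for real $K$,
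\begin{equation}\label{wres}
\|(H(K)-z)^{-1}F\|_m\le C_m\Big(\la K\ra+|z|+\frac1{{\rm dist}(z,{\rm spec}\,H(K))}\Big)^{C(m+1)}\|F\|_m .
\end{equation}
The eigenvalue equation also shows that $P_f^\alpha\psi_P$ is localized and belongs to $\cF_\delta$ for every $\alpha$.

\subsection{Continuation of the resolvent}

Put $R_j(K)=(H(K)+j-z)^{-1}$. We have $a_kH(K)=(H(K-k)+1)a_k+\wh v(k)$. Hence the equation $(H(K)-z)W=F$ implies
\begin{equation}\label{pull}
a_{k_1}\cdots a_{k_n}W=R_n\Big(K-\sum_jk_j\Big)\Big[a_{k_1}\cdots a_{k_n}F-\sum_j\wh v(k_j)\prod_{i\ne j}a_{k_i}W\Big].
\end{equation}
Applied to $W=\psi_P$, this shows that $a_{k_1}\cdots a_{k_n}\psi_P$ equals $\prod_j\wh v(k_j)$ times a bounded analytic function with values in $\cF_\delta$.

Now let $W(K,z,P)=(H(K)-z)^{-1}\psi_P$, with $\Im z>0$ and $z$ close to a point of $(E_0+1,E_1+1)$. We iterate (\ref{pull}). For $n\ge1$, the $n$-phonon component of $W$ in position space is a constant times the symmetrization of
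\begin{align}
\int&e^{i(K-P')\cdot y_1+i\sum_{j\ge2}k_j\cdot y_j}\;\wh v(K-P')\prod_{j\ge2}\wh v(k_j)\label{comp}\\
&\times\big\la\Omega,R_n(P'-k_2-\dots-k_n)\cdots R_2(P'-k_2)R_1(P')W\big\ra\,\rd P'\rd k_2\cdots\rd k_n ,\nonumber
\end{align}
plus inhomogeneous terms of the same form that come from $\psi_P$.

Since $\Re z<E_0+2$, the resolvents $R_j$ with $j\ge2$ are regular. The resolvent $R_1(P')$ is a regular operator plus
$$
\zeta_0(P')\,\frac{|\psi_{P'}\ra\la\psi_{P'}|}{E(P')+1-z},
$$
where $\zeta_0$ is a cutoff equal to one near the shell $E(P')+1=\Re z$.

Plane waves with small imaginary momenta belong to $\cF_{-\delta}$, and $\wh v$ is integrable. Thus (\ref{comp}) is a norm convergent integral of rank one operators on $\cF_{-\delta}$, applied to $W$. It is analytic in $K$ near $\bR^d$. It continues analytically in $z$ across the real axis, by deforming the $|P'|$-contour in the region where $\zeta_0=1$.

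We use (\ref{comp}) for $1\le n\le n_0$. For $n=0$ and for $n>n_0$ we use instead
\begin{equation}\label{high}
W=(H(K)+C_0)^{-1}\big((z+C_0)W+\psi_P\big),
\end{equation}
with $C_0$ large. The vacuum component of this map has rank one. Its restriction to the components $n>n_0$ has norm $O(1/n_0)$, and we fix $n_0$ so that this is below $1/4$. The result is an equation
$$
W=\cB(K,z)W+W_0(K,z,P)
$$
on $\cF_{-\delta}$. Here $\cB$ and $W_0$ are analytic, and $\cB$ is a compact operator plus one of norm at most $1/4$.

The identity $H(K)\Omega=\frac12K^2\Omega+a^*(v)\Omega$ shows that each regular resolvent, applied to $\Omega$, tends to zero as its momentum tends to infinity. By dominated convergence, $\|\cB(K,z)\|\le1/2$ for large $|K|$. The analytic Fredholm theorem now shows that $W$ extends meromorphically in $(K,z)$ across real $K$ and $z$. The extension is analytic in $P$. For large $|K|$ it has no singularities, and it is bounded together with all its derivatives.

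\subsection{Absence of poles on the energy shell}

We define
$$
\chi(P,k)=-\wh v(k)\,W(P-k,E(P)+1,P).
$$
We regard $\chi$ as a meromorphic function of $(K,E)$, with values in a Banach space of analytic functions of the direction of $P$. Its set of real singular points is an analytic set, and it is invariant under rotations of $K$. It is therefore determined by a real analytic subset $Z$ of the $(|K|,E)$ plane. We claim that $Z$ contains no curve.

A curve on which $|K|$ is constant is impossible. By analyticity, the polar set of $W$ would then contain points with $K$ real and $\Im z>0$, where the resolvent is regular.

Any other curve gives a real hypersurface $z=z_0(K)$ in the polar set of $W$. Consider a generic point of this hypersurface. The bound $\|(H(K)-z)^{-1}\|\le1/\Im z$ shows that the pole is simple. Its residue is $-\pi_K\psi_P$, where $\pi_K$ is the eigenprojection of $H(K)$ at $z_0(K)$. For $\varphi\in{\rm Ran}\,\pi_K$, formula (\ref{pull}) gives
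$$
\big(E(P)+1-z_0\big)\la\psi_P,a_{K-P}\varphi\ra=-\wh v(K-P)\la\psi_P,\varphi\ra
$$
for almost every $|P|<r_1$. The scalar product on the left is square integrable in $P$, and the right side is smooth. Hence the right side vanishes on the shell $E(P)+1=z_0$. This says that the residue of $\chi$ vanishes, so $\chi$ is regular at the point considered. The claim follows.

Thus $Z$ is discrete. It is also bounded in $|K|$, locally uniformly in $E$. Its projection $\cE$ onto the energy axis is therefore locally finite. For $E\notin\cE$, the function $\chi$ is smooth with values in $\cF_{-\delta}$ and decays rapidly in $k$. By continuity it satisfies
\begin{equation}\label{chieq}
(H(K)-E-1)\chi=-\wh v(k)\psi_P ,
\end{equation}
as well as the boundary values of the identities (\ref{pull}) and (\ref{comp}). We put
$$
\tau=\big\la\psi_{P'},\wh v(k')\chi+\wh v(k)a_{k'}\psi_P\big\ra .
$$
This is smooth, and it agrees with (\ref{tau}) by (\ref{pull}).

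\subsection{The localized part}

Define $\ell$ by (\ref{chi}). Equation (\ref{eig}) follows from (\ref{chieq}) and the identity $H(K)a_{k'}^*=a_{k'}^*(H(K-k')+1)+\wh v(k')$. It remains to show that $\ell$ is localized.

By (\ref{pull}), the vector $a_{k'}\chi$ equals $-\tau_\theta\psi_{P'}/(E'-E-i0)$ plus a smooth, rapidly decaying function of $k'$. The higher components of $\chi$ are obtained from it by applying the regular resolvents $R_j$, $j\ge2$, at $z=E+1$. When $E'=E$, these are exactly the resolvents that generate the components of $\psi_{P'}$ through (\ref{pull}). Therefore, in each $n$-phonon component, the singular terms of $\chi$ and of the integral in (\ref{chi}) have the same numerators on the shell. It follows that every component of $\ell$ is a Schwartz function.

To control large $n$, write (\ref{eig}) as $(H(K)-z)\ell=F$, where $F$ is localized. Then $\ell$ satisfies (\ref{high}) with $F$ in place of $\psi_P$. Fix $m$. If $n_0$ is large, the resulting equation for ${\bf1}(N>n_0)\ell$ is a contraction both in $\cF_{-\delta}$ and in the norm $\|(Y+N)^m\cdot\|$. Its unique solution is therefore finite in the latter norm. One more use of (\ref{high}) supplies the factor $1+P_f^2$.

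All these expressions are smooth in $(P,k)$ and linear in $\chi$ and $\wh v(k)\psi_P$. This gives the asserted regularity and decay of $\ell$.

\subsection{The optical theorem and positivity}

Let $\chi_s$ be given by (\ref{chi}) with $i0$ replaced by $is$, $s>0$. By (\ref{eig}),
$$
(H(K)-E-1-is)\chi_s=-\wh v(k)\psi_P+o(1)\qquad(s\to0),
$$
with an error that tends to zero in every norm $\|\cdot\|_m$. We take the imaginary part of the scalar product with $\chi_s$. The norm of the integral in (\ref{chi}) consists of a direct term and an exchange term with a smooth kernel. Hence $s\|\chi_s\|^2\to\pi\int\delta(E'-E)|\tau|^2\rd P'$, and (\ref{opt}) follows.

Finally let $|k|\to\infty$. Expand $H(K)=\frac12K^2-K\cdot P_f+H(0)$ on the vector $\psi_{P'}$. This produces a vector
$$
\varphi_K=2|K|^{-2}\psi_{P'}+O(|K|^{-3})\quad\mbox{with}\quad (H(K)-z)\varphi_K=\psi_{P'}+O(|K|^{-3})
$$
in $\cF_\delta$. Since $W$ is bounded in $\cF_{-\delta}$, and the second resolvent in (\ref{tau}) is bounded, we obtain
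$$
\tau=-\wh v(k)\wh v(k')\big(4|k|^{-2}\la\psi_{P'},\psi_P\ra+O(|k|^{-3})\big).
$$
This is nonzero for almost every large $k$. Proposition \ref{prop:scat} is proved. $\;\Box$

\section{A priori bounds}\label{sec:apriori}

In this section and the next, $z=\lambda+i\eta$ with $\lambda\in\bR$. We write $u=u(z)=i\int_0^\infty e^{izt}u(t)\rd t$ for the Laplace transform of the solution of (\ref{eff}). Put
$$
f_z=\wh\gamma(z)f',\qquad G=\zeta(P)\big(E(P)+\e\Sigma(P)-z\big)^{-1}.
$$
Then
\begin{equation}\label{stat}
(E-z)u=f_z-\e\Sigma u-\sqrt\e\,\Pi\cV u^-,\qquad u=G\big(f_z-\sqrt\e\,\Pi\cV u^-\big).
\end{equation}
We first estimate everything in terms of $U=\|u\|+\e^{-1/2}\|f_z\|$. For example, $\|(E-z)u\|\le\sqrt\e\La^CU$. When an expression contains free variables $y$ or $r$, its norm includes the $L^2$ norm in these variables.

\subsection{Recollisions}

We use the weights
$$
w(x)=\la x\ra^{-2d},\qquad\om(x)=\la x\ra^{-(d-1)/2},\qquad\om_*(x)=\la x\ra^{1/4}\om(x),
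$$
and we abbreviate $w_y=w(\bx-y)$, and similarly for $\om$ and $\om_*$.

\begin{lemma}\label{lem:G}
The kernel of $G$ is bounded by $C\om(\bx-\bx')$. For fixed points $y,y_1,y_2,r$,
$$
\|\om_{*y}Gw_r\|\le C,\qquad\|w_yGw_r\|\le C\om(y-r),\qquad\|\om_{y_1}\om_{y_2}Gw_r\|\le C\min_i\om(y_i-r).
$$
\end{lemma}

{\it Proof.} The symbol of $G$ is radial. For $|x|\ge1$, the angular integration gives $|x|^{-(d-1)/2}e^{\pm i\rho|x|}$ times amplitudes that are uniformly smooth in $\rho=|P|$.

If the real part of the denominator stays away from zero, the radial integral is bounded. Otherwise, linearize the denominator at the zero $\rho_0$ of its real part. The two reciprocals differ by a bounded function. The reciprocal of the linearization has a bounded Fourier transform, so the radial integral is again bounded. The same argument applies for $|x|\le1$.

The three operator bounds follow by computing Hilbert--Schmidt norms. For the first, $\om_*^2$ and $\om^2$ have total decay exponent $2d-5/2>d$. For the third, every point $\bx$ is at distance at least $\frac12{\rm diam}\{y_1,y_2,r\}$ from one of the three points. The product of the squares of the other two weights is integrable, because $2(d-1)>d$. $\;\Box$

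\begin{lemma}\label{lem:contact}
For $e\in\{b,c\}$,
\begin{gather}
\|\om_{*y}e_yu\|\le\sqrt\e\La^CU,\qquad
\|\om_{y_1}\om_{y_2}c_{y_1}c_{y_2}u\|\le\e\La^CU,\label{contact}\\
(1-\Pi)\cV u^-=\int b_r^*w_rh_r\,\rd r\quad\mbox{with}\quad\|h\|\le\e(\La L)^CU .\label{block}
\end{gather}
\end{lemma}

{\it Proof.} Write $\cV=\int b_r^*w_r\cV_r\,\rd r$. The kernel of $\cV_r$ is $\La$-tame in the distances from $r$ of the incoming polaron, the outgoing polaron and the new $c$-phonon. We use repeatedly that creation and annihilation operators cost at most $(n_*+3)^{1/2}$. In particular $\|\cV_ru^-\|\le\La^C\|u\|$.

By (\ref{stat}),
$$
e_yu=-\sqrt\e\,e_y\int b_r^*\,Gw_r\,\Pi\cV_ru^-\rd r .
$$
The first bound in Lemma \ref{lem:G} gives the first inequality in (\ref{contact}).

For the second inequality we apply $c_{y_1}c_{y_2}$ and the third bound in Lemma \ref{lem:G}. Moving annihilation operators through $\Pi$ turns it into another projection, which can be dropped. Since $\cV_r$ creates only one $c$-phonon, at least one of $c_{y_1},c_{y_2}$ acts on $u$. We attach the weight $\om(y_i-r)$ to that one. Now $\om(y_i-r)\le C\la\bx-r\ra^C\om_{y_i}$, and the polynomial factor is absorbed by $\cV_r$. The first inequality in (\ref{contact}) then supplies a second factor $\sqrt\e$.

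Finally, $u=\Pi u$. On the range of $1-\Pi$, two old phonons $y_1,y_2$ therefore lie within $4L$ of the new phonon $y'$. In that case $1\le CL^C\la\bx-y'\ra^C\om_{y_1}\om_{y_2}$, and (\ref{block}) follows from (\ref{contact}). $\;\Box$

\subsection{The field near the polaron}

Let $\cV^{\rm out}$, $\cD$ and $\cD'$ be defined like $\cV$, with $\tau_\theta$ replaced, respectively, by
$$
\frac{\tau_\theta}{E'-E-i0},\qquad
\frac{\tau_\theta}{(E'+\e\Sigma'-z)(E'-E-i0)},\qquad
\frac{\Sigma'\,\tau_\theta}{(E'+\e\Sigma'-z)(E'-E-i0)} ,
$$
where $\Sigma'=\Sigma(P')$. In (\ref{stat}) we commute $e_y$ through $\cV$, and we apply the resolvent identity to the commutator. This gives
\begin{align}
e_yu=&-\sqrt\e\,[e_y,\cV^{\rm out}]u^-+\sqrt\e\,[e_y,\cD](E-z)u^-+\e^{3/2}[e_y,\cD']u^-\nonumber\\
&-\sqrt\e\,G\cV e_yu^-+\sqrt\e\,Ge_y(1-\Pi)\cV u^- .\label{near}
\end{align}
The first term is the outgoing wave of the collision in progress. The fourth term describes recollisions.

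The singular denominators lie on the same side of the real axis. We represent each of them as an integral over a positive time, for example
\begin{equation}\label{time}
(E'+\e\Sigma'-z)^{-1}=i\int_0^\infty e^{isz}e^{-is(E'+\e\Sigma')}\rd s .
\end{equation}
The radial derivative of $E$ does not vanish and $\Im\Sigma\le0$. So once these factors are integrated in $P'$ against a smooth function, integration by parts gives arbitrarily fast decay in the total time.

It follows that $w_y[e_y,\cV^{\rm out}]$, $w_y[e_y,\cD]$ and $w_y[e_y,\cD']$ have norm at most $\La^C$. With stronger polynomial weights, they also localize the incoming polaron near $y$. By Lemmas \ref{lem:G} and \ref{lem:contact}, we conclude from (\ref{near}) that
\begin{equation}\label{near2}
\big\|w_y\big(e_yu+\sqrt\e\,[e_y,\cV^{\rm out}]u^-\big)\big\|\le\e\La^CU .
\end{equation}

Let $J(P)$ be a $\La$-tame function and let $|\xi|\le\La$. The operator $\cV^*J(P)$ annihilates one $b$-quantum and one $c$-phonon near the polaron. We insert (\ref{near2}) for the $b$-quantum. The remaining annihilation operator either contracts with $\cV^{\rm out}$ or acts on $u$. In the second case (\ref{contact}) gives another factor $\sqrt\e$. Commuting $e^{i\e\xi\cdot\bx}$ through the localized operator $\cV^*J(P)$ costs $\e\La^C$. Hence
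\begin{gather}
\big\|\cV^*J(P)e^{i\e\xi\cdot\bx}u+\sqrt\e\,e^{i\e\xi\cdot\bx}m_J(P)u^-\big\|\le\e\La^CU,\label{feed}\\
m_J(P)=\int\frac{|\tau_\theta|^2J(P')}{E'-E-i0}\,\rd P'\rd k .\nonumber
\end{gather}
Note that $\Im m_1=\nu/2$.

\subsection{The norm of the effective solution}

\begin{lemma}\label{lem:norm}
Uniformly in $\lambda$, we have $U\le C\eta^{-1/2}|\wh\gamma(z)|$ and $\|u-u^-\|\le Ce^{-\La/C'}\eta^{-1/2}|\wh\gamma(z)|$, for some constant $C'>0$.
\end{lemma}

{\it Proof.} Let $\rho=1+\delta_2/\La$ with a small $\delta_2>0$. The vector $\tilde u=\rho^{N_c/2}u$ solves (\ref{stat}) with $\cV$ replaced by $\sqrt\rho\,\cV$. The preceding estimates therefore apply to it, with $\tilde U=\|\tilde u\|+\e^{-1/2}\|f_z\|$. Taking the imaginary part of the equation paired with $\tilde u$, we get
$$
\eta\|\tilde u\|^2+\frac\e2\la\tilde u,\nu\tilde u\ra=\sqrt{\rho\e}\,\Im\la\cV^*\tilde u,\tilde u^-\ra-\Im\la\tilde u,f_z\ra .
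$$
By (\ref{feed}), the first term on the right is at most $\frac{\rho\e}2\la\tilde u,\nu\tilde u\ra+\e^{3/2}\La^C\tilde U^2$. The component of $\tilde u$ without phonons is $Gf_z$, so the second term is at most $C|\wh\gamma(z)|^2$ by Lemma \ref{lem:G}.

Choose $\delta_2$ so that $(\rho-1)\e\sup\nu\le\eta$. Since $\e^{3/2}\La^C\ll\eta$, we obtain $\eta\|\tilde u\|^2\le C|\wh\gamma(z)|^2$. The second assertion follows because $\|u-u^-\|\le\rho^{-n_*/2}\|\tilde u\|$. $\;\Box$

\medskip
From now on we replace $u^-$ by $u$, at a cost smaller than any power of $\e$.

\section{Estimating the error terms}\label{sec:err}

In this section we prove the Main Lemma. We say that a $z$-dependent vector is $O(\e^a)$ if, for every $m$, its norm is at most
$$
C_m(\La S\Theta L)^C\,\e^{a-1/2}\la\lambda\ra^{-m}.
$$
Since $\wh\gamma$ decays rapidly, Lemma \ref{lem:norm} says that $u=O(\e^0)$.

For any function $\cR(z)$, the spectral theorem and the Schwarz inequality give
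\begin{equation}\label{inv}
\Big\|\int e^{-izt}(\bH-z)^{-1}\cR(z)\rd\lambda\Big\|\le C\eta^{-1/2}\|\cR\|_{L^2(\rd\lambda)},\qquad t\le1/\eta .
\end{equation}
Residuals that are $O(\e^{3/2})$ are therefore harmless, while those that are $O(\e)$ need a further argument.

\subsection{Local operators}

Let $F(Q,k_1,\dots,k_j)$ be a family of localized vectors. We define a map from $\cH_{\rm eff}$ to $\cH\otimes\cF_c\otimes\cF_b$ by
$$
[F]h=(2\pi)^{-d/2}\int b_{k_1}^*\cdots b_{k_j}^*\,e^{i(K-P_f)\cdot x}F(Q,k)\,\wh h(Q)\,\rd Q\rd k,\qquad K=Q-\sum_ik_i .
$$
Thus $\cP=[\psi_P]$ and $H[F]=[H(K)F]$.

We also allow $h$ to depend on the position $y$ of one annihilated $c$-phonon, as in $h=\om_yc_yu$. Then $F$ depends on the momentum $k_0$ of that phonon, $k_0$ is integrated over, and $Q=P+k_0$. In either case, for $j\le2$,
\begin{equation}\label{Fbound}
\|[F]h\|^2\le\La^C\|h\|^2\sup_Q\int\|F\|^2\rd k ,
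\end{equation}
where $\rd k$ includes $\rd k_0$ if it is present. Multiplication by a polynomial in $x-\bx$ or $y-\bx$ corresponds to differentiating $F$. Hence a tame $[F]$ is localized near the polaron and absorbs polynomial weights.

On $\cH\otimes\cF_c\otimes\cF_b$ we introduce
$$
\bH^{\rm ext}=\bH+N_c+\sqrt{1+\e}\,c(v_x).
$$

\begin{lemma}\label{lem:I}
(a) Suppose that in the state $\Phi$ at most three $c$-phonons lie within distance $2L$ of $x$. Then $\|\cI\Phi\|\le C\|(N+1)^{3/2}\Phi\|$. On states with no such phonon, $\cI^*\cI=\Gamma_x^2$.

(b) Let $\Phi=[F]h$ be such a state, with $F$ $(\La S\Theta)$-tame, and let $L$ be a sufficiently large power of $\La S\Theta$. Then $\bH\cI\Phi=\cI\bH^{\rm ext}\Phi$, up to $\|h\|$ times an arbitrarily high power of $\e$. With the same accuracy, a $c^*$ that is created near the polaron by a tame kernel may be replaced by $a^*$ under $\cI$.
\end{lemma}

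{\it Proof.} For fixed $x$, factor $\cF$ into the Fock spaces of the ball $\{|y-x|\le2L\}$ and of its complement. After $\Gamma_x$ is applied, the second factor is in the vacuum. The $c$-phonons outside the ball are therefore inserted isometrically. Each of those inside costs a factor $C(N+1)^{1/2}$. This proves (a).

Without the cutoff $\Gamma_x$, the relation $[H,a_y^*]=a_y^*+v_x(y)$ gives $\bH\cI=\cI\bH^{\rm ext}$ exactly. The cutoff commutes with everything in $\bH^{\rm ext}$ except $p^2$, because it equals one on the support of $v_x$. Its commutator with $p^2$ vanishes unless some phonon is at distance at least $L$ from $x$. By tameness this region contributes at most $C_m(\La S\Theta)^{C(m+1)}L^{-m}\|h\|$, for every $m$.

The last statement follows in the same way from $\cI a_y^*=\vartheta((y-x)/L)\,\cI c_y^*$. $\;\Box$

\medskip
Every vector below contains at most one $c$-phonon more than a configuration allowed by $\Pi$. So Lemma \ref{lem:I} always applies.

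\subsection{Averaging over the energy}

\begin{lemma}\label{lem:avg}
Let $F$ be $(\La S)$-tame and independent of $z$, with $j\in\{1,2\}$. Let $h(z)$ be a vector in the range of $\Pi$ on which $N_c-N_b=-j_0$, where $j_0\in\{0,1\}$. Assume that
$$
\|h\|\le C_m\La^C\e^{1/2}\la\lambda\ra^{-m}\quad\mbox{for all }m,\qquad\om_{y'}c_{y'}h=O(\e^{3/2}).
$$
Then there is a vector $\Xi=O(\e)$ such that
$$
(\bH-z)\Xi=\cI[F]h+\cR+O(\e^{3/2}),\qquad\int\|\cR\|^2\rd\lambda\le\frac{(\La S)^C\e}{\Theta}.
$$
\end{lemma}

{\it Proof.} Put
$$
F^\Theta=\big(H(K)-j-j_0-\lambda-i/\Theta\big)^{-1}F,\qquad\Xi=\cI[F^\Theta]h .
$$
By (\ref{wres}), the family $F^\Theta$ is $(\La S\Theta\la\lambda\ra)$-tame. The powers of $\la\lambda\ra$ are absorbed by the decay of $h$. Hence $\Xi=O(\e)$.

We apply $\bH-z$ and use Lemma \ref{lem:I}. The terms of $\bH^{\rm ext}$ that carry a factor $\sqrt\e$ or $\e$ are $O(\e^{3/2})$. So is the term $c(v_x)[F^\Theta]h$, by the second assumption on $h$. What remains is
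$$
\cI[F]h+i(\Theta^{-1}-\eta)\,\Xi .
$$
The part of $\Xi$ with a $c$-phonon within distance $2L$ of $x$ is again $O(\e^{3/2})$. On the other part $\cI$ is a contraction. By (\ref{Fbound}), it suffices to show that
\begin{equation}\label{avg}
\int\rd\lambda\;\sup_Q\int\|\Theta^{-1}F^\Theta\|^2\rd k\le\frac{(\La S)^C}\Theta .
\end{equation}

Since $j\ge1$, we may use $K$ as an integration variable in place of $k_j$. The resolvent then no longer depends on $Q$. We bound the supremum over $Q$ by Sobolev's inequality at fixed $K$. Let $\mu$ be the spectral measure of $H(K)$ in the vector $\partial_Q^\alpha F$, summed over $|\alpha|\le d$ and integrated over all the momenta, including $Q$ and $K$. It is a positive measure on $\bR$, independent of $\lambda$, of mass at most $(\La S)^C$. The left side of (\ref{avg}) is at most
$$
C\int\mu(\rd s)\int\frac{\Theta^{-2}\,\rd\lambda}{(s-j-j_0-\lambda)^2+\Theta^{-2}}=\frac{C\pi\,\mu(\bR)}\Theta .\qquad\Box
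$$

It is essential here that Lemma \ref{lem:norm} bounds $h$ for each $\lambda$, and not only in $L^2(\rd\lambda)$. By the triangle inequality, the lemma extends to $z$-dependent families of the form
\begin{equation}\label{Fz}
F(z)=\int_0^\infty e^{isz}F_s\,\rd s,\qquad\mbox{with }\la s\ra^2F_s\mbox{ uniformly }(\La S)\mbox{-tame}.
\end{equation}
We call a term $[F]h$ {\it averaged} if it is covered by Lemma \ref{lem:avg} or by this extension.

\subsection{The residual}

Our approximate solution is
$$
\Psi^{\rm app}(z)=\cI\big(\cP+\sqrt\e\,[\ell]+\e[q]\big)u .
$$
We write $\simeq$ for equality after applying $\cI$, up to $O(\e^{3/2})$. We have $N_c=N_b$ on $u$. Using (\ref{stat}), (\ref{contact}) and (\ref{block}), we find
\begin{align}
(\bH^{\rm ext}-z)\cP u\simeq{}&\cP f_z+\sqrt\e\,\Big[\wh v(k)\psi_P-\int\tau_\theta a^*_{K-P'}\psi_{P'}\rd P'\Big]u\nonumber\\
&+c(v_x)\cP u+\sqrt\e\,b(v_x)\cP u+\e\big[\tfrac12\phi(v)\psi_P-\Sigma\psi_P\big]u,\label{r1}\\
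\sqrt\e\,(\bH^{\rm ext}-z)[\ell]u\simeq{}&\sqrt\e\,\big[(H(K)-E-1)\ell\big]u+\e\Big[\int\wh v(k)\ell\,\rd k\Big]u\nonumber\\
&+\Big\{\sqrt\e\,[\ell](E-z)u+\e\,b^*(v_x)[\ell]u+\sqrt\e\,c(v_x)[\ell]u\Big\},\label{r2}\\
\e\,(\bH^{\rm ext}-z)[q]u\simeq{}&\e\big[(H(P)-E)q_P\big]u .\label{r3}
\end{align}
In (\ref{r2}), the second term is the contraction of $b(v_x)$ with the $b^*$ in $[\ell]$. The term in which $b(v_x)$ acts on $u$ is $O(\e^{3/2})$.

Two terms in (\ref{r1}) annihilate a particle near the polaron. We evaluate them by (\ref{near2}) and (\ref{near}), respectively:
\begin{align}
\sqrt\e\,b(v_x)\cP u\simeq{}&\e\Big[\int\wh v(k)(\chi-\ell)\,\rd k\Big]u,\label{r4}\\
c(v_x)\cP u\simeq{}&-\sqrt\e\,\Big[\int\frac{\tau_\theta\,\wh v(K-P')\psi_{P'}}{E'-E-i0}\rd P'\Big]u\nonumber\\
&+\Big\{\sqrt\e\,[F^{(1)}(z)](E-z)u-\sqrt\e\int v_x(y)\,\cP G\cV c_yu\,\rd y\Big\}.\label{r5}
\end{align}
Here $F^{(1)}(z)$ is the integral over $P'$ of $\wh v(K-P')\psi_{P'}$ against the kernel of $\cD$. By (\ref{time}) it has the form (\ref{Fz}).

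We add these formulas. The terms of order $\sqrt\e$ outside the braces cancel by (\ref{eig}). Those of order $\e$ add up to
$$
\e\big[\Phi_P-\Sigma\psi_P+(H(P)-E)q_P\big]u=0 .
$$
Thus only $\cP f_z$ and the five terms in braces remain. We treat the latter in turn.

\medskip
{\it Two simultaneous collisions.} The term $\e b^*(v_x)[\ell]u$ is averaged, with $j=2$ and $h=\e u$. The hypotheses on $h$ follow from Lemma \ref{lem:norm} and (\ref{contact}).

\medskip
{\it An old phonon present during a collision.} The term $\sqrt\e\,c(v_x)[\ell]u$ is averaged, with $j=1$ and $h=\sqrt\e\,\om_yc_yu$. The two hypotheses on $h$ are the two bounds in (\ref{contact}).

\medskip
{\it The two terms containing $(E-z)u$.} By (\ref{stat}) and (\ref{block}),
$$
(E-z)u=f_z-\sqrt\e\,\cV u+O(\e).
$$
The part with $f_z$ is averaged, with $j=1$ and $h=\sqrt\e f_z$. In the part with $\cV u$ we replace the new $c^*$ by $a^*$, using Lemma \ref{lem:I}, and include it in the localized vector. This gives an averaged term with $j=2$ and $h=\e u$.

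\medskip
{\it Recollisions.} In the last term of (\ref{r5}) we insert
$$
1=\vartheta\big((\bx-y)/S\big)+\big(1-\vartheta\big((\bx-y)/S\big)\big)
$$
between $\cV$ and $c_y$.

Consider first the far part. The operator $v_x(y)\cP$ localizes the outgoing polaron near $y$. By the second bound in Lemma \ref{lem:G} and by (\ref{contact}), this part has norm at most
\begin{equation}\label{far}
\sqrt\e\La^C\big\|{\bf1}(|\bx-y|\ge S)\,\om_yc_yu\big\|\le\e\La^CS^{-1/4}U .
\end{equation}

In the near part, we represent $G$ by (\ref{time}). The polaron starts within distance $2S$ of $y$ and is tested near $y$ after a time $s$. Its speed is bounded below, so the kernel decays rapidly in $s/(\La S)^C$. The new $c$-phonon is created near the starting point, and it can again be included in the localized vector. The result has the form (\ref{Fz}), with $j=1$ and $h=\sqrt\e\,\om_yc_yu$. Hence it is averaged.

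\subsection{Proof of the Main Lemma}

Let $\Xi$ be the sum of the correctors given by Lemma \ref{lem:avg} for all the averaged terms. We have shown that
$$
(\bH-z)(\Psi^{\rm app}-\Xi)=\wh\gamma(z)\cP f'+\cR,
$$
where
$$
\eta^{-1/2}\|\cR\|_{L^2(\rd\lambda)}\le\La^CS^{-1/4}+(\La S)^C\Theta^{-1/2}+(\La S\Theta L)^C\e^{1/2}.
$$
We choose $S$, and then $\Theta$, as powers of $\La$ so large that the first two terms are at most $\La^{-1}$. Next we choose $L$ as required by Lemma \ref{lem:I}. Finally we take $\kappa$ so small that $(\La S\Theta L)^C\e^{1/2}\le\La^{-1}$ for all the exponents $C$ that occur in the paper.

Now apply $(\bH-z)^{-1}$ and invert the Laplace transform. For $t\ge1$, the source term gives $e^{-it\bH}\wh\gamma(\bH)\cP f'$. By Duhamel's formula on a unit time interval, this differs from $\Psi_t$ by at most $C\sqrt\e$. The contribution of $\cR$ is at most $C\La^{-1}$ by (\ref{inv}). The inverse transform of $\Xi=O(\e)$ is at most $(\La S\Theta L)^C\e^{1/2}$.

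The inverse transform of $\Psi^{\rm app}$ is $\cI(\cP+\sqrt\e[\ell]+\e[q])u(t)$. Its last two terms are at most $\sqrt\e\La^C\|u(t)\|$. The bound $\|u(t)\|\le C$ is proved in (\ref{bound}) below, using only Section \ref{sec:apriori}. This completes the proof. $\;\Box$

\section{Computing the Wigner transform of the main term}

\subsection{The effective dynamics follows the Boltzmann equation}

Fix $T\le\La$ and $|\xi|\le\La$. Let $J_s(P)$ solve the dual Boltzmann equation
\begin{equation}\label{dual}
\partial_sJ_s=\big(i\xi\cdot\nabla E+\cQ\big)J_s,\qquad J_0=\zeta\tilde g .
\end{equation}
The integral in (\ref{main}) equals $\int|\wh f|^2J_T\,\rd P$.

On each energy shell, (\ref{dual}) is a contraction in the supremum norm. The operator $\cQ$ commutes with angular derivatives, and its radial derivatives are bounded. Differentiating (\ref{dual}) and using Duhamel's formula, we see that $J_s$ is $\La$-tame for $s\le\La$.

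Put $A_t=e^{i\e\xi\cdot\bx}J_{T-\e t}(P)$. For $t\ge1$, equation (\ref{eff}) gives
\begin{align*}
\frac{\rd}{\rd t}\la u,A_tu\ra={}&\big\la u,\big(\partial_tA_t+i[E,A_t]+i\e(\bar\Sigma A_t-A_t\Sigma)\big)u\big\ra\\
&+i\sqrt\e\,\big(\la u^-,\cV^*A_tu\ra-\la\cV^*A_t^*u,u^-\ra\big).
\end{align*}
Up to an error $\e^2\La^C\|u\|^2$, the first line is the expectation of
$$
\e\,e^{i\e\xi\cdot\bx}\big(-\partial_sJ+i\xi\cdot\nabla E\,J-\nu J\big).
$$

The estimates (\ref{contact}) and (\ref{near2}) involve only operators that are independent of $z$. By Plancherel's theorem and Lemma \ref{lem:norm}, they hold in $L^2([0,1/\eta],\rd t)$ with $U$ replaced by $C\eta^{-1/2}$. The derivation of (\ref{feed}) from them therefore applies at each time, also for the time dependent function $J$.

It follows that the main part of the second line is the expectation of $\e\,e^{i\e\xi\cdot\bx}$ times
$$
-i\big(m_J-\overline{m_{\bar J}}\big)(P)=\int\sigma(P',P)J(P')\rd P' .
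$$
The time integral of the error is at most $\e^{3/2}\La^C\eta^{-1}\le\e^{1/2}\La^C$. By (\ref{dual}), the main parts of the two lines cancel.

At time one we have $\|u(1)-e^{-iE(P)}f\|\le\sqrt\e\La^C$. Hence, for $\e\le T\le\La$,
\begin{equation}\label{effB}
\Big|\big\la u(T/\e),e^{i\e\xi\cdot\bx}\tilde g(P)u(T/\e)\big\ra-\int|\wh f|^2J_T\,\rd P\Big|\le\e^{1/2}\La^C .
\end{equation}
Taking $g=1$ and $\xi=0$, we obtain in particular
\begin{equation}\label{bound}
\sup_{t\le\La/\e}\|u(t)\|\le C .
\end{equation}

\subsection{Return to the electron}

The Hessian of $E$ is nondegenerate on the support of $\zeta$. By stationary phase, the kernel of $\zeta e^{-is(E+\e\Sigma)}$ is bounded by $\La^C\la s\ra^{-d/2}$ for $s\le\La/\e$. This is integrable in $s$.

We write (\ref{eff}) in Duhamel form and argue as in Lemma \ref{lem:contact}. Using (\ref{bound}), we get for every $t\le\La/\e$
$$
\big\|{\bf1}(|\bx-y|\le5L)\,c_yu(t)\big\|\le\sqrt\e\,(\La L)^C .
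$$
So up to this error, no $c$-phonon lies within distance $5L$ of the polaron. Moreover, the kernels of $\cP$ and $g(p)$ are negligible beyond distance $L$, and so is the part of the cloud removed by $\Gamma_x$. The factorization in the proof of Lemma \ref{lem:I} then allows us to drop $\cI$:
$$
\Big|\big\la\cI\cP u,e^{i\e\xi\cdot x}g(p)\cI\cP u\big\ra-\big\la u,\cP^*e^{i\e\xi\cdot x}g(p)\cP u\big\ra\Big|\le\sqrt\e\,(\La L)^C .
$$
On the relevant momenta,
$$
\cP^*e^{i\e\xi\cdot x}g(p)\cP=e^{i\e\xi\cdot\bx}\big\la\psi_{P+\e\xi},g(P-P_f)\psi_P\big\ra ,
$$
which differs from $e^{i\e\xi\cdot\bx}\tilde g(P)$ by at most $C\e\La$. Together with the Main Lemma and (\ref{effB}), this proves (\ref{main}) for $T\ge\e$. For $T\le\e$, it follows directly from $\|\Psi_t-\cP e^{-itE}f\|\le C\sqrt\e$. Part (ii) is proved.

\subsection{The heat equation}

The functions $f$ allowed in part (ii) are dense among all wave packets of energy below $E_1$. Both terms in (\ref{main}) are quadratic forms in $f$ that are bounded uniformly in $\e$, $T$ and $\xi$. The first statement of part (iii) follows. It also suffices to prove (\ref{heat}) for $f$ as in part (ii).

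Fix an energy shell. By rotation invariance, $\cQ\nabla E=-\nu_1\nabla E$. By part (i), $\nu_1>0$ and $\cQ$ is invertible on continuous functions of mean zero. Put $\xi'=\xi/\sqrt T$. Let $J^{(2)}=O(|\xi'|^2)$ solve
$$
\cQ J^{(2)}=\frac{(\xi'\cdot\nabla E)^2}{\nu_1}-D|\xi'|^2 ;
$$
the right side has mean zero by the definition of $D$. Then $J^*=1+i\xi'\cdot\nabla E/\nu_1+J^{(2)}$ satisfies
$$
\big(i\xi'\cdot\nabla E+\cQ\big)J^*=-D|\xi'|^2J^*+O(|\xi'|^3).
$$
Since (\ref{dual}) is a contraction, its solution with wave vector $\xi'$ and initial value one satisfies
$$
J_T=e^{-D|\xi|^2}+O(T^{-1/2}),
$$
uniformly on the support of $\wh f$. Inserting this into (\ref{main}), with $g=1$, gives (\ref{heat}). The proof of Theorem \ref{thm} is complete. $\;\Box$

\end{document}
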